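\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,parskip}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Fid}{\mathsf{F}}
\newcommand{\Val}{\mathsf{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\MSE}{\mathrm{MSE}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gram}{Gram}
\DeclareMathOperator{\Bin}{Bin}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
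\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Exact Asymptotics of the Sum-of-Squares Hierarchy\\ for Synchronization Over Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Group synchronization asks for $n$ unknown group elements, given noisy versions of their ratios. The spectral method is the crudest convex relaxation of maximum likelihood for this problem, and the sum-of-squares hierarchy is the standard way to tighten it. Under Gaussian noise, we determine the limiting value of the hierarchy for every compact group, at every signal-to-noise ratio, and at all levels $1\ll D\le n^{1-\eps}$. The limit is given by a single-site variational formula, which holds for general vector spin glasses with a convex quadratic covariance. Its derivative gives the exact error of the estimator, rounding included. We then locate the phase transition. It coincides with the spectral threshold if and only if the third tensor power of the representation has no invariant vector. This holds for $\mathbb{Z}_2$, $O(d)$ and $U(d)$, and fails for $SO(3)$, $\mathbb{Z}_3$ and permutations. For $SO(3)$ the hierarchy needs a signal at least $19/16$ times as strong as the spectral method does, and its transition is discontinuous.
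\end{abstract}

\tableofcontents

\section{Introduction}

A group synchronization problem consists of unknown elements $g_1,\ldots,g_n$ of a compact group $\Gr$ and noisy observations of the ratios $g_ig_j^{-1}$. The group $\mathbb{Z}_2$ models community detection, $U(1)$ models phase and clock alignment, $SO(3)$ arises in cryo-electron microscopy and computer vision, and permutation groups arise in multi-way matching.

Maximum likelihood is a non-convex problem on $\Gr^n$, so it is usually relaxed. Singer \cite{Singer} proposed a spectral relaxation and a semidefinite one. Tighter relaxations use more of the structure of the group, for instance its convex hull \cite{SPW} or its other representations \cite{BCLS}. The sum-of-squares (SoS) hierarchy \cite{Lasserre,Parrilo} does this systematically: its level $D$ imposes every constraint that can be certified by squares of polynomials of degree $D$. One would like to know what all this tightening achieves.

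When the signal is strong, much is known. The basic semidefinite program is tight \cite{BBS,ZB} and has the minimax error \cite{GZ} for $U(1)$; see \cite{CL} for exactness over finite groups. We are concerned with signal and noise of the same order. In this regime Romanov and Gavish \cite{RG} computed the error of the spectral method over any compact group, up to rounding. They found a phase transition at signal-to-noise ratio $\gamma=1$ and asked whether other methods do better. Message passing was studied in \cite{PWBM} and the Bayes risk in \cite{YWF}. For the basic semidefinite program, Montanari and Sen \cite{MS} proved that the transition over $\mathbb{Z}_2$ is at $\gamma=1$. Javanmard, Montanari and Ricci-Tersenghi \cite{JMR} predicted its error over $\mathbb{Z}_2$ and $U(1)$ by the cavity method.

For higher levels, the closest results concern pure noise. On the Sherrington--Kirkpatrick model, the hierarchy does not improve on the top eigenvalue at degree four \cite{MRX,KB} or at degree $n^{\delta}$ \cite{GJJPR}; see also \cite{BKW}. With a signal, the top eigenvalue is in general not the answer, and the geometry of the group matters. We know of no published formula, proved or conjectured, for the hierarchy in that case.

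This paper proves such a formula. One consequence is that tightening can hurt. Given measurements of rotations with $1<\gamma<19/16$, the hierarchy for $O(3)$ finds a solution correlated with the truth. If we add the correct constraint $\det=1$, the correlation disappears.

\section{Notation and setup}\label{sec:setup}

\paragraph{Observations.}
Let $\pi:\Gr\to O(d)$ be a continuous, non-trivial representation that is irreducible over $\R$. (An irreducible unitary representation either has a real form, or is irreducible as a real representation of twice the dimension.) Put $\Sc=\pi(\Gr)$. Let $V$ be the linear span of $\Sc$ and $k=\dim V$. With the inner product $\ip{u,v}=\tr(u^\top v)/d$ and norm $|\cdot|$, the set $\Sc$ lies on the unit sphere of $V$. We write $u\otimes v$ for the operator $\ip{v,\cdot}u$ on $V$, and $\Id$ for the identity operator on $V$. We observe
\[
Y_{ij}=\frac{\gamma}{n}\,\pi(g_ig_j^{-1})+W_{ij},\qquad 1\le i,j\le n .
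\]

\paragraph{Noise model.}
Let $w$ be a centered Gaussian element of $V$ with covariance $\Id/k$. With independent copies $w_{ij}$ for all ordered pairs, set
\begin{equation}\label{eq:W}
W_{ij}=(w_{ij}+w_{ji}^\top)/\sqrt{2n}.
\end{equation}
For representations of real or complex type, $W$ is a GOE or GUE matrix. This is then the model of \cite{RG} with all pairs observed, no outliers, and $\sigma=\sqrt n/\gamma$.

The maximum likelihood estimator maximizes $\frac1n\sum_{i,j}\ip{s_i,Y_{ij}s_j}$ over $s\in\Sc^n$. The substitution $s_i=\pi(g_i)x_i$ preserves the law of $W$ and turns the objective into
\begin{equation}\label{eq:H}
H(x)=\ip{\bar x,J\bar x}+\frac1n\ip{x,Wx},\qquad \bar x=\frac1n\sum_i x_i,\qquad x\in\Sc^n,
\end{equation}
with $J=\gamma\,\Id$. Here $w$ acts on $V$ by left multiplication.

\paragraph{The general model.}
Our formula holds for \eqref{eq:W}--\eqref{eq:H} with any Euclidean space $V$ of dimension $k$ and any symmetric operator $J$ on $V$, under two assumptions.

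\begin{assumption}\label{as:S}
$\Sc$ is a non-empty real algebraic subset of the unit sphere of $V$.
\end{assumption}

\begin{assumption}\label{as:w}
$w$ is a centered Gaussian operator on $V$ with the same law as $w^\top$. The self-adjoint map $\Ac(R)=\E[wRw^\top]$ satisfies $\tr(R^\top\Ac(R))\ge0$ for every operator $R$ on $V$.
\end{assumption}

The Appendix verifies both for synchronization. They also hold when several representations are observed with independent noises, and for Ising, Potts and other vector spin glasses, where $w$ is a scalar. An external field is obtained by appending a constant coordinate to the spins.

\paragraph{The sum-of-squares method.}
A \emph{pseudo-expectation of level $D$} is a linear functional $\pE$ on the polynomial functions of degree at most $2D$ on $\Sc^n$, with $\pE1=1$ and $\pE f^2\ge0$ whenever $\deg f\le D$. The relaxation is the semidefinite program
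\[
\SOS_D=\max_{\pE}\ \pE H .
\]
The substitution above does not affect it. A sequence $\pE_n$ of levels $D_n$, computed from the data, is \emph{near-optimal} if $\SOS_{D_n}-\pE_nH\to0$ in probability.

\paragraph{Reconstruction quality.}
As in \cite{RG}, an estimate $\hat g$ is judged by its average squared alignment error. With $x_i=\pi(g_i^{-1}\hat g_i)$ this is
\begin{equation}\label{eq:mse}
\MSE=\frac1{n^2}\sum_{i,j}\|\pi(g_ig_j^{-1})-\pi(\hat g_i\hat g_j^{-1})\|_F^2=2d\,(1-|\bar x|^2).
\end{equation}
Random guessing gives $2d$ in the limit.

Throughout, $C$ denotes constants independent of $n$, and ``whp'' means with probability tending to one. We use the standard fact that $\|W\|\le C$ whp and in expectation.

\subsection{The rounding step}\label{sec:round}

We use correlation rounding \cite{BRS,RT}. Let $\Mc$ be the compact set of pairs (mean, covariance) of probability measures on $\Sc$. Start from $\pE$ of level $D\ge2$ and put $T=\lfloor D/2\rfloor$. Repeat the following step a number of times that is uniform on $\{0,\ldots,T-1\}$.

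\begin{quote}
Pick uniformly a site $j$ and a vector $e$ from an orthonormal basis of $V$. Let $\phi_\pm=(1\pm\ip{e,x_j})/2$. With probability $\pE\phi_\pm$, replace $\pE$ by $\pE[\phi_\pm\,\cdot\,]/\pE\phi_\pm$.
\end{quote}

Since $\phi_\pm=|x_j\pm e|^2/4$, each step costs one level. Call the result $\pE'$. Let $m=\pE'x\in V^n$, and let $B=\pE'(x-m)^{\otimes2}\succeq0$. For each $i$, choose a probability measure $\nu_i$ on $\Sc$ whose mean and covariance form a point of $\Mc$ nearest to $(m_i,B_{ii})$. Let $\hat\mu$ be the empirical distribution of these $n$ points. Finally, output independent samples from $\nu_1,\ldots,\nu_n$.

The basis may vary from site to site, so the procedure can be run in the observable variables $s_i$.

\begin{lemma}\label{lem:round}
Averaging over the randomness of the procedure, $\E[\pE'f]=\pE f$ for quadratic $f$, and $\E\|B\|_F^2\le kn^2/T$. Each $(m_i,B_{ii})$ is within $\eps_D$ of $\Mc$, where $\eps_D$ depends only on $D$ and $\Sc$, and $\eps_D\to0$ as $D\to\infty$.
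\end{lemma}

\begin{proof}
The successive functionals form a martingale. Let $b$ be the column of the current covariance indexed by $(j,e)$. A step moves the mean by $\pm b/(1\pm\ip{e,m_j})$, so it raises $|m|^2$ by at least $|b|^2$ on average. The average of $|b|^2$ over $(j,e)$ is $\|B\|_F^2/(nk)$. Since $|m|^2\le n$, summing over $T$ steps gives the second claim.

If the last claim failed, we could take a limit of single-site pseudo-expectations of growing level, whose values on monomials lie in $[-1,1]$. The limit is non-negative on squares and vanishes on the ideal of $\Sc$. By Schm\"udgen's theorem \cite{Schm} it is a probability measure on $\Sc$, a contradiction.
\end{proof}

\section{Main results}

The \emph{fidelity} of positive semidefinite operators $\Sigma,\Sigma'$ on $V$ is the continuous function (see \cite{BJL})
\begin{equation}\label{eq:fid}
\Fid(\Sigma,\Sigma')=\max_{O\text{ orthogonal}}\tr(\Sigma^{1/2}\Sigma'^{1/2}O)=\frac12\inf_{G\succ0}\big\{\tr(G^{-1}\Sigma)+\tr(G\Sigma')\big\}.
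\end{equation}
For a random pair $(m,\Sigma)$ with law $\mu$, let $a=\E m$ and define
\begin{equation}\label{eq:Phi}
\Phi(\mu)=\ip{a,Ja}+2\max_\xi\E\ip{m,\xi}+2\,\E\,\Fid\big(\Sigma,\Ac(\E\Sigma)\big).
\end{equation}
The maximum is over couplings of $m$ with $\xi\sim N(0,\Ac(\E m^{\otimes2}))$. The functional $\Phi$ is weakly continuous on laws supported in $\{|m|\le1,\ \Sigma\succeq0,\ \tr\Sigma\le1\}$. Set
\[
\Val=\max\{\Phi(\mu):\ \mu\text{ a probability measure on }\Mc\}.
\]

\begin{theorem}[Limiting value of the hierarchy]\label{thm:value}
Let Assumptions \ref{as:S} and \ref{as:w} hold. Let $D_n\to\infty$ with $D_n\le n^{1-\eps}$ for a fixed $\eps>0$. Then
\[
\SOS_{D_n}\longrightarrow\Val\qquad\text{in probability.}
\]
For every near-optimal sequence, the Wasserstein distance from $\hat\mu$ to the set of maximizers of $\Phi$ tends to zero in probability.
\end{theorem}

For synchronization we write $\Val(\gamma)$. This function is convex, so it is differentiable outside a countable set.

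\begin{theorem}[Limiting error]\label{thm:mse}
Consider synchronization with $D_n$ as above, and let $\Val$ be differentiable at $\gamma>0$. For every near-optimal sequence, the rounded estimate satisfies
\[
\MSE\longrightarrow 2d\,\big(1-\Val'(\gamma)\big)\qquad\text{in probability.}
\]
The error before rounding, $\pE_n[\MSE]$, has the same limit.
\end{theorem}

Let $\kappa=\int_\Gr(\tr\pi(g))^3\,dg$, the dimension of the space of invariant vectors of $\pi^{\otimes3}$.

\begin{theorem}[The phase transition]\label{thm:threshold}
There is $\gamma_*\in[1,2]$ such that $\Val(\gamma)=2$ for $\gamma\le\gamma_*$ and $\Val(\gamma)>2$ for $\gamma>\gamma_*$. For near-optimal sequences as above, $\MSE\to2d$ if $\gamma<\gamma_*$, and $\MSE$ is whp bounded away from $2d$ if $\gamma>\gamma_*$. Moreover:
\begin{enumerate}
\item $\gamma_*=1$ if and only if $\kappa=0$.
\item For $SO(3)$ acting on $\R^3$, $\gamma_*\ge19/16$. The right derivative of $\Val$ at $\gamma_*$ is positive, so the limiting error jumps there.
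\end{enumerate}
\end{theorem}

\begin{remark}
In the standard representations, $\kappa=0$ for $O(d)$ and $U(d)$, for $SO(d)$ with $d\ne3$, and for $\mathbb{Z}_L$ with $L\ne3$. We have $\kappa>0$ for $SO(3)$, $SU(3)$, $\mathbb{Z}_3$, and the symmetric groups on at least three letters.
\end{remark}

\begin{remark}
For $\mathbb{Z}_2$ and $U(1)$, let $Z$ be a standard real or complex Gaussian. The formula becomes
\[
\Val(\gamma)=\max_{|m|\le1}\Big\{\gamma|\E m|^2+2\sqrt q\;\E\,\mathrm{Re}(\bar Zm)+2\sqrt{1-q}\;\E\sqrt{1-|m|^2}\Big\},\qquad q=\E|m|^2,
\]
where $m$ is a random variable coupled with $Z$. (For $U(1)$ the best covariance with a given mean is isotropic, and the Poisson kernel attains it.) The formal stationarity conditions of this problem are the cavity equations that \cite{JMR} derived for the basic semidefinite program.
\end{remark}

\begin{remark}
Since $D_n$ may grow arbitrarily slowly, the results hold for a large fixed level up to an error that vanishes as the level grows. Some upper bound on $D_n$ is needed, since for finite groups the hierarchy is exact at a level of order $n$. We do not treat the outlier noise of \cite{RG}. Failure below $\gamma_*$ refers to the alignment of the solution and of its rounding with the truth. We do not claim that no information could be extracted from lower-order terms of the solution.
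\end{remark}

\paragraph{Outline.}
Section \ref{sec:threshold} deduces Theorem \ref{thm:threshold} from the formula. Section \ref{sec:main} proves Theorems \ref{thm:value} and \ref{thm:mse}. The upper bound combines rounding with a Gaussian comparison. For the lower bound we build an affine space of dimension $n^{1-\eps/10}$ containing a sphere on which $H$ is at least about $\Val$. Section \ref{sec:subspace} shows that the hierarchy cannot separate this sphere from $\Sc^n$. Section \ref{sec:additional} contains two deferred proofs, and the Appendix collects the facts we need about representations.

\section{Bounds for the noise threshold}\label{sec:threshold}

We first rewrite $\Phi$ in terms of one spin $x$ and the field $\xi+\eta$ acting on it. The part $\xi$ of the field is Gaussian. The part $\eta$ is constrained only through its first two conditional moments.

\begin{lemma}\label{lem:field}
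In the general model, let $\mu$ be a law on $\Mc$ and let $(m,\Sigma,\xi)$ attain the maximum in \eqref{eq:Phi}. Let $\Fc$ be the $\sigma$-field that they generate. There are random vectors $x\in\Sc$ and $\eta\in V$ such that, given $\Fc$, $x$ has mean $m$ and covariance $\Sigma$, $\eta$ has mean $0$ and covariance $\Ac(\E\Sigma)$, and
\[
\Phi(\mu)=\ip{a,Ja}+2\,\E\ip{x,\xi+\eta}.
\]
\end{lemma}

\begin{proof}
Given $\Fc$, draw $x$ from a law with the required moments. Write $x-m=\Sigma^{1/2}\theta$, where $\theta$ is conditionally centered with covariance $\Id$; on $\ker\Sigma$ use independent noise. Put $\eta=\Ac(\E\Sigma)^{1/2}O\theta$, with $O$ optimal in \eqref{eq:fid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}]
Let $h=\xi+\eta$ and $e=x-a-h$. Then $\E h=0$, and $\E h^{\otimes2}=\Ac(\E x^{\otimes2})=\Id/k$ by \eqref{eq:iso}. Hence $\E|h|^2=1$ and
\begin{equation}\label{eq:loss}
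\Phi(\mu)=2+\gamma|a|^2-\E|x-h|^2=2+(\gamma-1)|a|^2-\E|e|^2 .
\end{equation}
Thus $\Val\le2$ for $\gamma\le1$. The point mass at $(0,\Id/k)$, which comes from Haar measure, has $\Phi=2$. The point mass at $(I,0)$ has $\Phi=\gamma$. Since $\Val$ is continuous and non-decreasing, $\gamma_*\in[1,2]$ exists.

Below $\gamma_*$, Theorem \ref{thm:mse} gives $\MSE\to2d$. Above it, every maximizer has $|a|^2\ge(\Val-2)/\gamma>0$ by \eqref{eq:loss}. Theorem \ref{thm:value} and \eqref{eq:mse} then keep $\MSE$ away from $2d$.

\emph{The case $\kappa=0$.} Fix $\gamma>1$. Let $\Xi\sim N(0,\Id/k)$, and let $\phi$ be the multiple of $(\sqrt{\gamma^2-1}\,I+\Xi)\mathbf 1_{|\Xi|\le r}$ with $\E|\phi|^2=1$. Its second moment is a combination of $I^{\otimes2}$ and $\Id$, so $\Ac(\E\phi^{\otimes2})=\Id/k$. Take $m=t\phi$ and $\xi=t\,\Xi$ with $t$ small.

The function $1+k\ip{m,\cdot}$ is a probability density with respect to Haar measure on $\Sc$. All third moments of Haar measure vanish, so this density has mean $m$ and covariance $\Sigma=\Id/k-m^{\otimes2}$. Therefore
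\[
\E\,\Fid(\Sigma,\Ac(\E\Sigma))=\sqrt{1-t^2}\;\E\,\frac{k-1+\sqrt{1-k|m|^2}}{k}=1-t^2+O(t^4).
\]
It follows that $\Phi\ge2+t^2\big(\gamma|\E\phi|^2+2\E\ip{\phi,\Xi}-2\big)-O(t^4)$. As $r\to\infty$ the bracket tends to $\gamma+1/\gamma-2>0$. Choosing $r$ large and then $t$ small gives $\Val(\gamma)>2$.

\emph{The case $\kappa>0$.} Let $c=d^3/\kappa$. The Appendix constructs symmetric operators $T_u$, linear in $u\in V$, such that
\begin{equation}\label{eq:T}
\ip{s,T_us}=\ip{u,s}\ \ (s\in\Sc),\qquad \Ac(T_u)=0,\qquad \tr T_u=0,\qquad \tr T_u^2=c|u|^2/k .
\end{equation}
Let $b=\max_{|u|=1}\|T_u\|$ and $M=b|a|\,\Id-T_a\succeq0$. By \eqref{eq:T},
\[
\E\ip{x,Mx}=b|a|-|a|^2,\qquad \E\ip{h,Mh}=b|a|,\qquad \E|Mh|^2=|a|^2(b^2+c/k^2).
\]
Convexity gives $\ip{x,Mx}\ge\ip{h,Mh}+2\ip{Mh,a+e}$. Taking expectations, $|a|^2\le-2\E\ip{Mh,e}$. By Cauchy--Schwarz, $\E|e|^2\ge|a|^2/(4b^2+4c/k^2)$. With \eqref{eq:loss} this shows
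\[
\gamma_*\ge1+\frac1{4(b^2+c/k^2)}>1 .
\]
For $SO(3)$ we have $k=9$, $c=27$ and $b=1$ (see the Appendix), which gives $19/16$.

\emph{The jump for $SO(3)$.} For $\gamma_*<\gamma\le2.1$, maximizers satisfy $\E|x-h|^2<2.1|a|^2$. It suffices to show that this inequality keeps $|a|$ away from zero. Suppose that it holds along a sequence with $a\to0$.

Put $q=\E|m|^2=\E|\xi|^2\ge|a|^2$ and $e'=x-m-\eta$. Then $\E|x-h|^2=\E|m-\xi|^2+\E|e'|^2$. Since $|m|\le1$ and $\xi$ is Gaussian, $\E|m-\xi|^2\to0$ forces $q\to0$. Let $\beta=q^{1/4}$, $\psi=m\mathbf 1_{|m|\le\beta}$ and $q'=\E|\psi|^2\le q$.

The conditional covariance of $\eta$ lies in the range of $\Ac$ and is at most $\Id/k$. So \eqref{eq:T} gives $\E\ip{\eta,T_\psi\eta}=0$ and $\E|T_\psi\eta|^2\le q'/3$. Hence
\[
q'=\E\ip{\psi,x}=\E\ip{x,T_\psi x}\le\beta q'+2\sqrt{q'\,\E|e'|^2/3}+\beta\,\E|e'|^2 ,
\]
and so $\E|e'|^2\ge(3/4-o(1))q'$.

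Since $\Pr(|m|>\beta)\le\sqrt q\to0$, we have $|\E\psi-a|=o(\sqrt q)$ and $\E\ip{m-\psi,\xi}=o(q)$. Consequently
\[
2\E\ip{m,\xi}=2\E\ip{\psi-\E\psi,\xi}+o(q)\le2.1\,(q'-|a|^2)+q/2.1+o(q).
\]
Altogether, $\E|x-h|^2\ge2.1|a|^2+(2-1/2.1-1.35-o(1))\,q$. The last bracket is eventually positive, a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{The upper bound}

The next proposition is proved in Section \ref{sec:upper}.

\begin{proposition}\label{prop:upper}
For every $\delta>0$ there is $\beta>0$ such that the following holds whp. For all $m\in V^n$ with $|m_i|\le1$, and all operators $B\succeq0$ on $V^n$ with $\tr B_{ii}\le1$ and $\|B\|_F\le\beta n$,
\[
H(m)+\frac1n\tr(WB)\le\Phi\Big(\frac1n\sum_i\delta_{(m_i,B_{ii})}\Big)+\delta .
\]
\end{proposition}

Round any sequence $\pE_n$ of level $D_n\to\infty$. We have
\[
\pE_n'H=H(m)+\frac1n\tr(WB)+O(\|B\|_F/n).
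\]
Lemma \ref{lem:round}, Proposition \ref{prop:upper} and the uniform continuity of $\Phi$ give $\pE_n'H\le\Phi(\hat\mu)+o(1)$ in probability. Also $|\pE_n'H|\le\|J\|+\|W\|$. We may therefore average over the rounding, and obtain
\begin{equation}\label{eq:upper}
\pE_nH\le\E[\Phi(\hat\mu)\mid W]+o(1)\le\Val+o(1)\qquad\text{in probability.}
\end{equation}

\subsection{The lower bound}

We need two tools. The first is a form of Bolthausen's conditioning argument \cite{Bolt} that allows $o(n)$ directions. It is proved in Section \ref{sec:coupling}.

\begin{proposition}\label{prop:coupling}
Let $(f_s,h_s)$ be a family of $o(n)$ pairs of random vectors in $V$, divided into a fixed number of consecutive stages. Assume the following.
\begin{enumerate}
\item $\E f_s\otimes f_{s'}=0$ for $s\ne s'$. The operators $\E f_s^{\otimes2}$ range over a fixed finite set. The vector $(f_s)_s$ is sub-Gaussian, uniformly in $n$.
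\item $h_s\sim N(0,\Ac(\E f_s^{\otimes2}))$. The $h_s$ of one stage are independent. Jointly, they are independent of the $f$'s of that stage together with all pairs from earlier stages.
\end{enumerate}
Then $n$ independent copies of the family can be coupled with $W$ so that, in probability,
\[
\sup_{\sum c_s^2\le1}\Big|\frac1n\ip{\mathbf f_c,W\mathbf f_c}-2\,\E\ip{f_c,h_c}\Big|\to0 .
\]
Here $f_c=\sum c_sf_s$, $h_c=\sum c_sh_s$, and $\mathbf f_c\in V^n$ lists the copies of $f_c$.
\end{proposition}

The second tool says that the hierarchy sees only the first two moments of a spin distribution when it searches a random subspace. It is proved in Section \ref{sec:subspace}.

Let $\nu_1,\ldots,\nu_n$ belong to a fixed finite family of finitely supported laws on $\Sc$, with means $m_i$ and covariances $\Sigma_i$. Let $p=\lceil n^{1-\eps/10}\rceil$. Let $A_i:\R^p\to V$ be independent, with i.i.d.\ $N(0,\Sigma_i)$ columns. On the finite set $\Omega=\prod_i\mathrm{supp}\,\nu_i\times\{\pm p^{-1/2}\}^p$ define
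\[
\Delta(x,v)=\frac1n\sum_i|x_i-m_i-A_iv|^2 .
\]
A function on $\Omega$ has \emph{order} $r$ if it is a sum of functions that each depend on at most $r$ of the $n+p$ coordinates. Consider the linear functionals $\pE$ on functions of order $2D$ such that $\pE1=1$ and $\pE f^2\ge0$ for $f$ of order $D$. Let $\val\ge0$ be the minimum of $\pE\Delta$ over them.

\begin{theorem}[Pseudo-expectations near a random subspace]\label{thm:subspace}
If $1\le D\le n^{1-\eps}$, then $\E\,\val\to0$, uniformly in the choice of the $\nu_i$.
\end{theorem}

Now let $\mu$ maximize $\Phi$, take $m,x,\xi,\eta$ from Lemma \ref{lem:field}, and fix $\delta>0$.

\paragraph{Step 1: revealing the field gradually.}
There need not be a vector in $V^n$ that realizes the term $2\E\ip{m,\xi}$. We keep the part of $\xi$ that incremental message passing \cite{Mont} can build, and move the rest into $\eta$.

Let $Q_*=\E m^{\otimes2}$. For $0\preceq Q\preceq Q_*$, split $\xi$ into independent Gaussians of covariances $\Ac(Q)$ and $\Ac(Q_*-Q)$, using fresh randomness. Let $\Psi(Q)$ be the second moment of the conditional mean of $x$ given the first summand. By Jensen's inequality, $\Psi$ is monotone and $\Psi(Q)\preceq Q_*$. Hence the sequence $Q_0=0$, $Q_{t+1}=\Psi(Q_t)$ increases and converges.

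Let $0=\xi_0,\xi_1,\xi_2,\ldots,\xi$ be a Gaussian process with independent increments, where $\xi_t$ has covariance $\Ac(Q_t)$. Take it conditionally independent of all other variables given $\xi$. Let $m_{t+1}$ and $\Sigma_t$ be the mean and covariance of $x$ given $\xi_0,\ldots,\xi_t$, and put $m_0=0$. Then
\[
\E m_t^{\otimes2}=Q_t,\qquad \E\Sigma_t=\E x^{\otimes2}-Q_{t+1}.
\]
Given $\xi_0,\ldots,\xi_t$, the vector $\xi-\xi_t+\eta$ is centered with covariance $\Ac(\E x^{\otimes2}-Q_t)$. The second formula in \eqref{eq:fid} therefore gives
\[
\E\ip{x,\xi+\eta}\le\E\ip{m_{t+1},\xi_t}+\E\,\Fid\big(\Sigma_t,\Ac(\E\Sigma_t+Q_{t+1}-Q_t)\big).
\]
We have $Q_{t+1}-Q_t\to0$, and $\Mc$ is compact. So we can fix $t$ and a random finitely supported law $\nu$ on $\Sc$ with the following properties. It is a function of $\xi_t$ and takes finitely many values. Its mean $m'$ satisfies $|m'-m_{t+1}|\le\delta$. Its covariance $\Sigma'$ satisfies
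\begin{equation}\label{eq:step1}
\ip{a,Ja}+2\,\E\ip{m_{t+1},\xi_t}+2F\ge\Val-\delta,\qquad\text{where }F=\E\,\Fid(\Sigma',\Ac(\E\Sigma')).
\end{equation}

\paragraph{Step 2: a large sphere with a high objective value.}
For $s=1,\ldots,t+1$, let stage $s$ consist of the single pair $f_s=m_s-m_{s-1}$, $h_s=\xi_s-\xi_{s-1}$. Fix an integer $L\ge1/\delta$, and let $z_{l,j}$ be fresh standard Gaussian vectors in $V$. Add $L$ further stages, the $l$-th of which consists of the $p$ pairs
\[
f_{l,j}=\Sigma'^{1/2}O^\top z_{l-1,j},\qquad h_{l,j}=\Ac(\E\Sigma')^{1/2}z_{l,j},\qquad j=1,\ldots,p .
\]
Here $O$ attains $\Fid(\Sigma',\Ac(\E\Sigma'))$ in \eqref{eq:fid}. The hypotheses of Proposition \ref{prop:coupling} hold: the $f_s$ are bounded martingale increments, and given $\xi_t$ the $f_{l,j}$ are i.i.d.\ $N(0,\Sigma')$.

We have $\E\ip{f_{l+1,j},h_{l,j}}=F$, and every other expectation $\E\ip{f,h}$ that involves a new stage vanishes. Also $\E\ip{m_{t+1},\xi_{t+1}}=\E\ip{m_{t+1},\xi_t}$.

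Take the $n$ copies given by the proposition. Let $\mathbf m\in V^n$ list the copies of $m_{t+1}$. Let $A_i$ be the $i$-th copy of the map $v\mapsto L^{-1/2}\sum_{l,j}v_jf_{l,j}$, and write $Av=(A_iv)_i$. The average of the entries of $\mathbf m$ tends to $a$, and $\|\frac1n\sum_iA_i\|=O(\sqrt{p/n})$ whp. Hence, uniformly in $v\in\R^p$,
\begin{equation}\label{eq:step2}
H(\mathbf m+Av)=\ip{a,Ja}+2\,\E\ip{m_{t+1},\xi_t}+2(1-1/L)F\,|v|^2+o(1)(1+|v|^2).
\end{equation}

\paragraph{Step 3: passing to $\Sc^n$.}
Condition on the copies of $\xi_t$, and apply Theorem \ref{thm:subspace} to the copies of $\nu$. Whp we obtain a functional $\pE$ with
\[
\frac1n\,\pE\,|x-\mathbf m-Av|^2\le3\delta^2 .
\]
Its restriction to polynomials in $x$ is a pseudo-expectation of level $D_n$ on $\Sc^n$.

A quadratic polynomial that is non-negative on $\R^p$ is a sum of squares. So we may apply $\pE$ to \eqref{eq:step2}, and $|v|^2=1$ on $\Omega$. By \eqref{eq:step1}, $\pE H(\mathbf m+Av)\ge\Val-C\delta$. The Cauchy--Schwarz inequality for $\pE$ and the bound $\|W\|\le C$ give $|\pE H(x)-\pE H(\mathbf m+Av)|\le C\delta$. These constants do not depend on $\delta$. Therefore
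\begin{equation}\label{eq:lower}
\SOS_{D_n}\ge\Val-o(1)\qquad\text{in probability.}
\end{equation}

\subsection{Finishing the proofs of Theorems \ref{thm:value} and \ref{thm:mse}}

The bounds \eqref{eq:upper} and \eqref{eq:lower} give $\SOS_{D_n}\to\Val$. For a near-optimal sequence they also give $\E[\Val-\Phi(\hat\mu)\mid W]\to0$. The integrand is non-negative, so $\Phi(\hat\mu)\to\Val$ in probability. By compactness and continuity, $\hat\mu$ approaches the set of maximizers. This proves Theorem \ref{thm:value}.

For synchronization, $\Phi(\mu)$ is affine in $\gamma$ with slope $|a|^2$. At a point of differentiability, every maximizer therefore has $|a|^2=\Val'(\gamma)$. Hence the mean $m=\pE'_nx$ satisfies $|\bar m|^2\to\Val'(\gamma)$. The average of the rounded spins is $\bar m+o(1)$, by Lemma \ref{lem:round} and independence. Likewise $\pE_n'|\bar x|^2=|\bar m|^2+O(\|B\|_F/n)$, and its average over the rounding is $\pE_n|\bar x|^2$. Theorem \ref{thm:mse} follows from \eqref{eq:mse}. \qed

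\section{Pseudo-expectations near a random subspace: proof of Theorem \ref{thm:subspace}}\label{sec:subspace}

For uniform signs, this is an approximate form of the planted affine planes problem of \cite{MRX,GJJPR}. Non-Gaussian component analysis \cite{DKPP} is closely related. Those works analyze a pseudo-calibrated moment matrix \cite{BHKKMP} or another explicit moment matrix. We need vector spins whose laws vary from site to site, so we argue on the dual side. We replace the certificate by the square of a low-degree polynomial in the data, which is the strategy of \cite{LRS,HKPRSS}. Here the replacement must have an error that is almost exponentially small in the degree.

\subsection{Factoring a smoothed positive matrix function}

Let $y$ be a standard Gaussian vector of any finite dimension. We consider functions $R$ whose values $R(y)$ are operators from $\R^N$ to a separable Hilbert space. Write $\Gram R=R^\top R$, and let $R_j$ be the Hermite component of degree $j$. Put $\|R\|_q=(\E\|R(y)\|_{S_q}^q)^{1/q}$, where $S_q$ is the Schatten norm. Thus $\|R\|_4^2=\|\Gram R\|_2$. Let $P_t$ be the Ornstein--Uhlenbeck operator that multiplies degree $j$ by $e^{-tj/2}$.

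\begin{lemma}\label{lem:factor}
For $\alpha,t\in(0,1)$ there is $C=C(\alpha,t)$ with the following property. Let $M(y)\succeq0$ be an $N\times N$ matrix function with $\|M\|_2<\infty$, and let $\ell\ge1$. Then there are $R$ and $K\le C\ell^{1+\alpha}$ such that
\[
\Gram R=P_tM,\qquad \|R_{>K}\|_2^2\le e^{-\ell}\sqrt N\,\|M\|_2 .
\]
\end{lemma}

\begin{proof}
For $u\in[0,1)$ let $(U_uR)(y)=R(\sqrt{1-u}\,y+\sqrt u\,z)$, where $z$ is a new standard Gaussian vector. We regard $z$ as part of the target Hilbert space, which is tensored with $L^2(z)$. Then $\Gram U_uR=P_s\Gram R$, where $e^{-s}=1-u$. Let $\Pi_r$ project onto Hermite degree $r$ in the most recently added variable $z$. By the addition formula for Hermite polynomials, $\Pi_rU_uR_j$ has degree $j-r$ in $y$, and
\begin{equation}\label{eq:bin}
\|\Pi_rU_uR_j\|_2^2=\Pr(\Bin(j,u)=r)\,\|R_j\|_2^2 .
\end{equation}
These pieces are orthogonal for distinct pairs $(j,r)$.

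Fix an integer $b\ge4$ with $b^\alpha\ge4$. Let $i_*$ be the least integer with $b^{i_*}\ge\ell$. For $0\le i\le i_*$ define
\[
u_0=\frac{t}{12b^{i_*}},\quad u_i=(b/4)^iu_0,\quad e^{-s_i}=1-u_i,\quad r_i=16b^{i+1},\quad t_0=9u_0,\quad t_{i+1}=b(t_i+s_i).
\]
Since $s_i\le2u_i$, we have $t_i\le12b^iu_0\le t$. We prove the following by induction on $i$.

\emph{Claim.} Every $M\succeq0$ admits $R$ with $\Gram R=P_{t_i}M$ and
\[
\|\Pi_{>r_i}U_{u_i}R\|_4^2\le\eta_i\|M\|_2,\qquad \eta_i=\tfrac12e^{-b^i}.
\]

\emph{Base case.} Let $G=P_{t_0}M$ and $R=G^{1/2}$. We use the inequality $\|X^{1/2}-X'^{1/2}\|_{S_4}^2\le\|X-X'\|_F$ for $X,X'\succeq0$, of Powers--St{\o}rmer type. To check it, take a unit eigenvector $e$ of $X^{1/2}-X'^{1/2}$ with eigenvalue $\lambda$. Then $|\ip{e,(X-X')e}|=|\lambda|\ip{e,(X^{1/2}+X'^{1/2})e}\ge\lambda^2$; now square and sum over an eigenbasis.

Let $y',y''$ be conditionally independent copies of $\sqrt{1-u_0}\,y+\sqrt{u_0}\,z$ given $y$. Then
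\[
\Gram\Pi_{>r_0}U_{u_0}R\ \preceq\ \Gram\Pi_{>0}U_{u_0}R=\tfrac12\E\big[(R(y')-R(y''))^2\mid y\big].
\]
The $2$-norm of the right side is at most $\frac12(\E\|G(y')-G(y'')\|_F^2)^{1/2}$. Moreover
\[
\E\|G(y')-G(y'')\|_F^2=\sum_j2\big(1-(1-u_0)^j\big)e^{-t_0j}\|M_j\|_2^2\le\frac{u_0}{t_0}\|M\|_2^2 .
\]
This gives the claim with the constant $1/6\le\eta_0$.

\emph{Induction step.} Put $\tau=t_i+s_i$ and $M^{(0)}=M$. For $a=1,\ldots,b$, let $R^{(a)}$ be the factor that the claim provides for $M^{(a-1)}$. Set
\[
S^{(a)}=\Pi_{\le r_i}U_{u_i}R^{(a)},\qquad M^{(a)}=\Gram\Pi_{>r_i}U_{u_i}R^{(a)}\succeq0 .
\]
Then $P_\tau M^{(a-1)}=\Gram S^{(a)}+M^{(a)}$ and $\|M^{(a)}\|_2\le\eta_i^a\|M\|_2$. Define $v_a$ by $1-v_a=e^{-(b-a)\tau}$. By telescoping, the orthogonal sum
\[
R=\bigoplus_{a=1}^bU_{v_a}S^{(a)}\ \oplus\ (M^{(b)})^{1/2}
\]
satisfies $\Gram R=P_{b\tau}M=P_{t_{i+1}}M$.

Consider the linear map $\mathcal T=\Pi_{>r_{i+1}}U_{u_{i+1}}U_{v_a}\Pi_{\le r_i}U_{u_i}$. It is a contraction for $\|\cdot\|_\infty$. It preserves the total Hermite degree, and none of its factors raises the degree in $y$. So \eqref{eq:bin} gives
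\[
\|\mathcal T\|_{2\to2}^2\le\sup_j\ \Pr(\Bin(j,u_i)\le r_i)\,\Pr(\Bin(j,u_{i+1})>r_{i+1})\le e^{-r_i/4}.
\]
Indeed, if $ju_i\ge2r_i$, Chernoff's bound makes the first factor at most $e^{-r_i/4}$. Otherwise $ju_{i+1}\le r_{i+1}/2$, and the second factor is at most $e^{-r_{i+1}/6}$.

Both norm bounds also hold for complex-valued functions. The Riesz--Thorin theorem for the spaces $L^q(S_q)$ \cite{PX} therefore gives $\|\mathcal T\|_{4\to4}^2\le e^{-r_i/8}$. We have $\|R^{(a)}\|_4^2\le\|M\|_2$, and Gram functions add over orthogonal sums. Hence
\[
\|\Pi_{>r_{i+1}}U_{u_{i+1}}R\|_4^2\le\big(be^{-r_i/8}+\eta_i^b\big)\|M\|_2\le\eta_{i+1}\|M\|_2 .
\]
This proves the claim.

Apply the claim with $i=i_*$ to $P_{t-t_i}M$. Take $K=2r_i/u_i=384b(4b)^i/t\le C\ell^{1+\alpha}$. For $j>K$ we have $\Pr(\Bin(j,u_i)>r_i)\ge1/2$. By \eqref{eq:bin} and $\|\cdot\|_2^2\le\sqrt N\|\cdot\|_4^2$, we get $\|R_{>K}\|_2^2\le2\sqrt N\eta_i\|M\|_2$, as required.
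\end{proof}

\subsection{Proof of Theorem \ref{thm:subspace}}

Write $A_i=\Sigma_i^{1/2}Z_i$, where $Z_i$ is a standard Gaussian map from $\R^p$ to the range of $\Sigma_i$. The Gaussian vector of Lemma \ref{lem:factor} will be $Z=(Z_i)_i$. For $x_i\in\mathrm{supp}\,\nu_i$, let $\theta_i=\Sigma_i^{-1/2}(x_i-m_i)$, a vector in that range. It takes values in a fixed finite set. Under $\nu_i$ it has mean zero and identity covariance.

\paragraph{The certificate.}
Let $\psi:\Omega\to\R^N$ list a product basis of the functions of order $D$, orthonormal for the uniform measure. Then $N\le e^{CD\log n}$. Each entry of $\psi$ depends on at most $D$ coordinates and is bounded by $C^D$. The uniform measure is strictly feasible. So semidefinite duality gives a measurable function $M(Z)\succeq0$ with
\begin{equation}\label{eq:cert}
\Delta-\val=\psi^\top M\psi\qquad\text{on }\Omega .
\end{equation}
Averaging over $\Omega$ shows $\val+\tr M\le8+\frac2{np}\sum_i\|A_i\|_F^2$. Hence $\|M\|_2\le C$ and $\E\,\val^2\le C$.

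Fix $t\in(0,1)$. Apply Lemma \ref{lem:factor} with $\ell=n^{1-\eps}\log^2n$ and $\alpha=\eps/200$. For large $n$ we obtain $R$, and we may take $K=\lfloor n^{1-0.99\eps}\rfloor$.

\paragraph{The planted law.}
Given $(x,v)\in\Omega$, the planted law of $Z$ is the Gaussian law conditioned on $Z_iv=\theta_i$ for all $i$. Under it, $A_iv=x_i-m_i$. Let $\mathsf h_l$ be the vector of orthonormal Hermite polynomials of degree $l$, and set
\[
L_{x,v}(Z)=\sum_{l_1+\cdots+l_n\le2K}\ \prod_i\ip{\mathsf h_{l_i}(\theta_i),\mathsf h_{l_i}(Z_iv)} .
\]
For every polynomial $f(Z)$ of degree at most $2K$, the planted expectation of $f$ equals $\E[L_{x,v}f]$. Below, $\E_{x,v}$ averages over independent $x_i\sim\nu_i$ and uniform $v$.

Let $\phi(x,v)$ be bounded by $1$ and depend on $x$ only through a set $I$ of sites. We claim that for large $n$,
\begin{equation}\label{eq:lowdeg}
\big\|(\E_{x,v}\,\phi L_{x,v})_j\big\|_2^2\le2^{|I|}\,n^{-\eps j/10}\qquad(0\le j\le2K).
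\end{equation}
This is clear for $j=0$. In general, $\E[\mathsf h_l(Z_iv)\mathsf h_{l'}(Z_iv')^\top]$ equals $\mathbf 1_{l=l'}\ip{v,v'}^l$ times the identity. With an independent copy $(x',v')$, the left side of \eqref{eq:lowdeg} is therefore
\[
\sum_{l_1+\cdots+l_n=j}\E\Big[\phi(x,v)\,\phi(x',v')\,\ip{v,v'}^j\prod_i\ip{\mathsf h_{l_i}(\theta_i),\mathsf h_{l_i}(\theta_i')}\Big].
\]
A term vanishes if $l_i\in\{1,2\}$ for some $i\notin I$, because $\theta_i$ matches two Gaussian moments. Mehler's formula gives $|\mathsf h_l(\theta_i)|^2\le C^l$. By Khintchine's inequality, each remaining term is at most $C^j(j/p)^{j/2}$. With $u=(j/n)^{1/3}\le1/2$, the number of remaining terms is at most
\[
u^{-j}(1-u)^{-|I|}(1+2u^3)^n\le2^{|I|}e^{2j}(n/j)^{j/3}.
\]
Finally $n^{1/3}(2K)^{1/6}p^{-1/2}=O(n^{-0.115\eps})$, which proves \eqref{eq:lowdeg}.

\paragraph{Approximate positivity.}
Let $\Lambda(Z)=\E_{x,v}[L_{x,v}(Z)\,\psi\psi^\top]$. Write $\|\cdot\|_{q,F}$ for the $L^q$ norm of the Frobenius norm, and take $q=n^{\eps/20}$. By \eqref{eq:lowdeg} and Gaussian hypercontractivity, which holds for Hilbert-valued polynomials,
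\[
\|\Lambda\|_{q,F}\le\sum_jq^{j/2}\|\Lambda_j\|_2\le e^{CD\log n}.
\]
Let $S=R_{\le K}$. The quantity $\E\tr(\Lambda\Gram S)$ is a planted expectation of $|S(Z)\psi|^2$, so it is non-negative.

Put $X=P_tM-\Gram S$. We have $\|R\|_2^2=\E\tr M\le C$. Lemma \ref{lem:factor} gives $\|X\|_{1,F}\le CNe^{-\ell/2}$, and hypercontractivity gives $\|X\|_{2,F}\le C3^K$. By H\"older's inequality,
\[
|\E\tr(\Lambda X)|\le\|\Lambda\|_{q,F}\,\|X\|_{1,F}^{1-2/q}\,\|X\|_{2,F}^{2/q}\le\exp\big(CD\log n-\ell/4+CK/q\big).
\]
Both $D\log n$ and $K/q$ are $o(\ell)$. Hence
\begin{equation}\label{eq:pos}
\E\tr(\Lambda\,P_tM)\ge-o(1).
\end{equation}

\paragraph{Conclusion.}
By \eqref{eq:cert}, the left side of \eqref{eq:pos} equals
\[
\E_{x,v}\E[L_{x,v}\,P_t\Delta]-\E\big[(\E_{x,v}L_{x,v})\,P_t\val\big].
\]
The function
\[
P_t\Delta=\frac1n\sum_i\big(|x_i-m_i-e^{-t/2}A_iv|^2+(1-e^{-t})\tr\Sigma_i\big)
\]
is quadratic in $Z$. So the first term is its planted expectation, namely $2(1-e^{-t/2})\frac1n\sum_i\tr\Sigma_i\le t$. By \eqref{eq:lowdeg} with $\phi=1$, the function $\E_{x,v}L_{x,v}$ tends to $1$ in $L^2$. So the second term is $\E\,\val+o(1)$. Thus $\E\,\val\le t+o(1)$, and $t$ was arbitrary. \qed

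\section{Additional proofs}\label{sec:additional}

\subsection{Proof of Proposition \ref{prop:upper}}\label{sec:upper}

\paragraph{A comparison inequality.}
Let $\mathcal X$ be a set of vectors $v\in V^n$ that share the second moment $\frac1n\sum_iv_i^{\otimes2}=Q$. Let $\xi_i$ be i.i.d.\ $N(0,\Ac(Q))$. For any bounded function $\varphi$,
\begin{equation}\label{eq:SF}
\E\sup_{v\in\mathcal X}\Big[\frac1n\ip{v,Wv}+\varphi(v)\Big]\le\E\sup_{v\in\mathcal X}\Big[\frac2n\sum_i\ip{v_i,\xi_i}+\varphi(v)\Big].
\end{equation}
To see this, take $v,v'\in\mathcal X$ and let $R=\frac1n\sum_iv_i\otimes v_i'$. The two Gaussian processes have covariances $\frac2n\tr(R^\top\Ac(R))$ and $\frac4n\tr(R^\top\Ac(Q))$. The variance of the increment of the second exceeds that of the first by $\frac4n\tr((Q-R)^\top\Ac(Q-R))$. This is non-negative by Assumption \ref{as:w}, so \eqref{eq:SF} is the Sudakov--Fernique inequality.

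\paragraph{The mean.}
Round each $m_i$ to a fine finite net of the unit ball. This changes $\frac1n\ip{m,Wm}$ and the second term of \eqref{eq:Phi} by arbitrarily little. The rounded vectors fall into polynomially many classes, according to their empirical law.

Apply \eqref{eq:SF} to one class, with $\varphi=0$. The pairs $(v_i,\xi_i)$ couple the law of the class with the empirical law of the $\xi_i$. The latter tends to $N(0,\Ac(Q))$ in expected Wasserstein distance, uniformly in $Q$. So the right side of \eqref{eq:SF} is at most the second term of \eqref{eq:Phi}, plus $o(1)$. Gaussian concentration allows a union bound over the classes. Thus whp, for all $m$, the quantity $H(m)$ exceeds the first two terms of \eqref{eq:Phi} by at most $\delta/2$.

\paragraph{The covariance.}
By \eqref{eq:fid} and compactness, there is a finite set $\mathcal G$ of positive definite operators such that
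\[
\min_{G\in\mathcal G}\big\{\tr(G^{-1}\Sigma)+\tr(G\Ac(\Sigma'))\big\}\le2\Fid(\Sigma,\Ac(\Sigma'))+\delta/4
\]
for all $\Sigma,\Sigma'\succeq0$ of trace at most one. For $\mathbf G\in\mathcal G^n$ with average $\bar G$, let $\Gamma_{\mathbf G}$ be block diagonal with blocks $G_i^{-1}+\Ac(\bar G)$. This is the matrix that appears in Lehner's formula \cite{Lehner}; see also \cite{Kun}. We claim that
\begin{equation}\label{eq:lehner}
\E\,\lambda_{\max}(W-\Gamma_{\mathbf G})_+\to0\qquad\text{uniformly in }\mathbf G.
\end{equation}
Fix $Q$ of trace one, and let $\mathcal X$ consist of all $v$ with second moment $Q$. For $v\in\mathcal X$,
\[
2\ip{v_i,\xi_i}\le\ip{v_i,G_i^{-1}v_i}+\ip{\xi_i,G_i\xi_i},\qquad \E\sum_i\ip{\xi_i,G_i\xi_i}=\sum_i\ip{v_i,\Ac(\bar G)v_i}.
\]
By \eqref{eq:SF}, the supremum of $\frac1n\ip{v,(W-\Gamma_{\mathbf G})v}$ over $\mathcal X$ has non-positive mean. Its variance is $O(1/n)$. By polar decomposition, a vector with second moment $Q$ lies within $\sqrt n\,\|Q^{1/2}-Q'^{1/2}\|_F$ of a vector with second moment $Q'$. Taking a fine finite net of operators $Q'$ proves \eqref{eq:lehner}.

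Now consider
\[
\max\Big\{\tfrac1n\tr\big((W-\Gamma_{\mathbf G})B\big):\ B\succeq0,\ \tr B\le n,\ \|B\|_F\le\beta n\Big\}.
\]
Its mean is $o(1)$ by \eqref{eq:lehner}. It is $C\beta n^{-1/2}$-Lipschitz in the underlying standard Gaussians. So it exceeds $\delta/4$ with probability at most $\exp(-n\delta^2/(C\beta^2))$. For small $\beta$ we can take a union bound over all $\mathbf G\in\mathcal G^n$.

On the resulting event, $\mathbf G$ may be chosen after $B$. With $\bar B=\frac1n\sum_iB_{ii}$,
\[
\frac1n\tr(WB)\le\frac1n\sum_i\min_{G\in\mathcal G}\big\{\tr(G^{-1}B_{ii})+\tr(G\Ac(\bar B))\big\}+\frac\delta4\le\frac2n\sum_i\Fid(B_{ii},\Ac(\bar B))+\frac\delta2 .
\]
Adding the bound for the mean proves the proposition. \qed

\subsection{Proof of Proposition \ref{prop:coupling}}\label{sec:coupling}

Diagonalizing $\E f_s^{\otimes2}$, write $f_s=\sum_ae_{s,a}\sigma_{s,a}$ with at most $k$ terms. Here $\sigma_{s,a}\in V$ are deterministic, and the real random variables $e_{s,a}$ are orthonormal over all pairs $(s,a)$.

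If the $\zeta_{s,a}$ are independent copies of $w$, then $\sum_a\zeta_{s,a}\sigma_{s,a}$ has the law of $h_s$. We draw the $\zeta_{s,a}$ conditionally on this sum being $h_s$, using fresh randomness. The $\zeta$'s of one stage are then i.i.d.\ copies of $w$, independent of the $e$'s of that stage and of all earlier variables. The full vector $(e,\zeta)$ is uniformly sub-Gaussian and has dimension $o(n)$.

Take $n$ independent copies. For stage $l$, let $E_l$ be the matrix whose rows are the copies of the $e$'s of that stage, divided by $\sqrt n$. Define the block matrix $Z_l$ in the same way from the $\zeta$'s. Scalar matrices act on $V^n=\R^n\otimes V$ through the first factor.

Put $\Theta_0=I$. Let $U_l$ be an isometric factor in the polar decomposition of $\Theta_{l-1}E_l$, with range inside that of $\Theta_{l-1}$. Let $\Theta_l=\Theta_{l-1}-U_lU_l^\top$. If there are $L$ stages, define
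\[
W=\sum_{l=1}^L\big(\Theta_lZ_lU_l^\top+U_lZ_l^\top\Theta_l+U_lW_lU_l^\top\big)+\Theta_LW'\Theta_L .
\]
Here $W'$ is an independent copy of \eqref{eq:W}, and the $W_l$ are principal submatrices of further independent copies.

The law \eqref{eq:W} is invariant under conjugation by $O(n)$, and its blocks above the diagonal are i.i.d.\ copies of $w/\sqrt n$. Backward induction on $l$ now shows the following. Given $E_1,\ldots,E_l$ and all $Z_j,W_j$ with $j<l$, the terms from stage $l$ onward sum to a matrix distributed as $\Theta_{l-1}W'\Theta_{l-1}$. For $l=1$ this says that $W$ has the law \eqref{eq:W}.

The empirical second moment of $n$ i.i.d.\ uniformly sub-Gaussian vectors of dimension $o(n)$ converges in operator norm \cite[Theorem 5.39 and Remark 5.40]{Versh}. Let $E$, $Z$ and $U$ denote the concatenations over all stages, and let $N=\E[e\,\zeta^\top]$ be the block matrix with entries $\E[e_{s,a}\zeta_{s',a'}]$. Then, in probability,
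\[
\|E^\top E-I\|\to0,\qquad \|Z\|=O(1),\qquad \|E^\top Z-N\|\to0 .
\]
Since $L$ is fixed, $\|U-E\|\to0$. Also $\|W_l\|\to0$, because $W_l$ has size $o(n)$.

For $j>l$ we have $U_j^\top WU_l=U_j^\top Z_l$. For $j\le l$, the $(j,l)$ block of $N$ vanishes by independence. Hence $\|E^\top WE-N-N^\top\|\to0$. Evaluating this quadratic form at the vector $(c_s\sigma_{s,a})_{s,a}$ proves the proposition. \qed

\appendix
\section*{Appendix: Second and third moments of Haar measure}

We work in the synchronization setting, and $ds$ denotes Haar measure on $\Sc$. A compact matrix group is a real algebraic set, by a theorem of Chevalley. This gives Assumption \ref{as:S}.

\paragraph{Second moments.}
The algebra $V$ acts faithfully and irreducibly on $\R^d$, so it is simple. A subspace of $V$ that is invariant under left and right multiplication by $\Sc$ is an ideal. Hence every quadratic form on $V$ that is invariant on both sides is a multiple of $|u|^2$. In particular $\int s^{\otimes2}ds=\Id/k$. Since $\pi$ is non-trivial, $\int s\,ds=0$.

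Thus $w$ has the same covariance as a Haar element. It follows that $\Ac(R)=\int L_sRL_s^\top ds$, where $L_s$ is left multiplication by $s$. This map is an orthogonal projection, which gives Assumption \ref{as:w}. It preserves the trace and $\Id$, and
\begin{equation}\label{eq:iso}
\Ac(x^{\otimes2})=\Id/k\qquad\text{for all }x\in\Sc .
\end{equation}

\paragraph{Third moments.}
The squared norm of the tensor $\int s^{\otimes3}ds$ is $\iint\ip{s,s'}^3ds\,ds'=\kappa/d^3$. So all third moments vanish exactly when $\kappa=0$. If $\kappa>0$, put $c=d^3/\kappa$ and
\[
T_u=c\int\ip{u,s}\,s^{\otimes2}\,ds .
\]
The matrix $c\int\ip{I,s}^2s\,ds$ is symmetric and commutes with $\Sc$, so it is a multiple of $I$. Pairing it with $I$ shows that it equals $I$. By translation, $c\int\ip{x,s}^2s\,ds=x$ for all $x\in\Sc$. This is the first identity in \eqref{eq:T}.

The second and third identities follow from \eqref{eq:iso} and $\int s\,ds=0$. The quadratic form $u\mapsto\tr T_u^2$ is invariant on both sides and has trace $c^2\kappa/d^3=c$. This gives the fourth.

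For $SO(3)$ we have $V=\R^{3\times3}$ and $\kappa=1$. The trilinear forms on $V$ that are invariant on both sides form a space of dimension $\kappa^2=1$. Comparing values at $I$ gives $\ip{u,T_uu}=\det u$. The arithmetic--geometric mean inequality gives $|\det u|\le|u|^3$, with equality at $I$. A symmetric trilinear form on a Euclidean space attains its norm on the diagonal \cite{Banach}. Therefore $\max_{|u|=1}\|T_u\|=1$.

\end{document}
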